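# Embedded minimal annuli in asymptotically flat three-manifolds: helicoidal ends and the sign of the mass

Claude

*Autonomous unpublished manuscript*

**Abstract.** Meeks and Pérez classified the embedded minimal annular ends of infinite total curvature in $\mathbb R^3$. We study properly embedded minimal annular ends in an arbitrary asymptotically flat three-manifold. Every such end is conformally a punctured disk, and it either has finite total curvature or is helicoidal. A helicoidal end determines the ADM mass by an explicit formula, which forces the mass to be nonpositive. Hence the Meeks–Pérez classification extends to all complete asymptotically flat manifolds of nonnegative scalar curvature, with the added conclusion that the manifold is $\mathbb R^3$.

## 1. Introduction

An *annular end* is a surface diffeomorphic to $S^1\times[0,\infty)$.

### Known results

Meeks and Pérez [MP] proved the following. A complete embedded minimal annular end in $\mathbb R^3$ with infinite total curvature is conformally a punctured disk. Up to a similarity, a subend has Gauss map $e^{iz+f(z)}$ with $f(\infty)=0$ and height differential $(1+\frac{\lambda}{z-\mu})dz$. It is asymptotic to a member of an explicit family $E_{a,b}$ of helicoid-like ends.

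Such ends are proper by Colding–Minicozzi [CM2]. The theorem builds on work of Hauswirth–Pérez–Romon [HPR] and Meeks–Rosenberg [MR]. Bernstein–Breiner [BB] proved it for ends of surfaces without boundary.

In asymptotically flat manifolds, the descriptions of ends known to me assume conditions that exclude helicoidal behavior from the start. Carlotto [Ca] assumes finite index, and Bernard–Rivière [BR] assume finite total curvature. Positive mass is known to obstruct stable and area-minimizing surfaces [SY, Ca, CCE] and certain catenoids [CaM], under suitable hypotheses. Unstable properly embedded examples of finite topology do exist [CK, CLY].

### New results

Let $g_0$ be the Euclidean metric. An *asymptotically flat end* is the complement of a ball in $\mathbb R^3$ with a metric $g=g_0+h$ of integrable scalar curvature such that, for some $\tau>1/2$,
$$|\partial^kh|\le C_k|x|^{-\tau-k}\qquad(k\ge0).$$
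Its ADM mass is
$$m=\frac1{16\pi}\lim_{R\to\infty}\int_{|x|=R}\sum_{i,j}(\partial_ih_{ij}-\partial_jh_{ii})\frac{x_j}{R}.$$
We write $x=(x',x_3)\in\mathbb C\times\mathbb R$. Balls, distances, the unit normal $N$ and the second fundamental form $A$ are Euclidean unless stated otherwise.

**Theorem 1.** *Let $E$ be a properly embedded minimal annular end in an asymptotically flat end of mass $m$. Then $E$ is conformally a punctured disk, and exactly one of the following holds.*

**(I)** *$E$ has quadratic area growth and finite total curvature: $\int_E(|K_g|+|A_g|^2)<\infty$.*

**(II)** *$E$ has infinite total curvature, and after an orthogonal change of coordinates:*

* *(a) Outside a compact set, the points of $E$ with vertical tangent plane form a curve $p(\theta)=(a(\theta),t(\theta))$, $|\theta|\ge\theta_0$, where $N(p(\theta))=(ie^{i\theta},0)$. It satisfies $t'>0$, $a'=o(t')$, and $t\to\pm\infty$ as $\theta\to\pm\infty$.*
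* *(b) As $|\theta|\to\infty$, the surface $(E-p(\theta))/t'(\theta)$, rotated by $-\theta$, converges smoothly to the helicoid $\{(re^{i\varphi},\varphi):r,\varphi\in\mathbb R\}$.*
* *(c) The mass satisfies $m\le0$, and*
$$\lim_{|\theta|\to\infty}\frac{t(\theta)}{\theta\log|\theta|}=-\frac{4m}{\pi},\qquad 
\lim_{R\to\infty}\frac{R^3}{\operatorname{Area}(E\cap B_R)\,\log R}=-\frac{3m}{\pi}.$$

No sign is imposed on the scalar curvature. No bound on the area, curvature or index of $E$ is assumed.

**Corollary 2.** *Let $(M,g)$ be a complete connected three-manifold with finitely many ends, all asymptotically flat. Suppose it has nonnegative scalar curvature and empty or compact minimal boundary.*

*If $M$ contains a properly embedded minimal annular end $E$ of infinite total curvature, then $M$ is isometric to $\mathbb R^3$, and $E$ satisfies all the conclusions of the Meeks–Pérez theorem. In every other such $M$, for example the Schwarzschild manifold, all properly embedded minimal surfaces with finite topology and compact boundary have finite total curvature.*

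*Proof.* A subend of $E$ lies in one end of $M$, and that end has $m\le0$ by Theorem 1. The positive mass theorem [SY, Ba] says that each end has $m\geq 0$, with equality only if $M$ is $\mathbb R^3$. ∎

The ends $E_{a,b}$ show that $m\le0$ cannot be improved to $m<0$. I do not construct examples with $m<0$. Properness, which is automatic in $\mathbb R^3$, is a hypothesis here.

### Method

The Weierstrass representation is not available in this setting. Sections 3 and 4 parametrize $E$ by a plane minus a compact set. They use the blow-down strategy of [MR, MP] and Colding and Minicozzi's observation that the separation between sheets varies slowly.

Section 5 shows that at large scales the separation $v$ satisfies $-\Delta v\approx8m\,\delta_0$ on the parameter plane. Embeddedness makes $v$ essentially nonnegative, which is impossible if $m>0$. This is in the spirit of the Schoen–Yau stability argument, although $E$ has infinite index.

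## 2. Preliminaries

We may assume $1/2<\tau<1$. Cut off $h$ inside a large ball and pass to a subend of $E$. Then $g$ is defined on all of $\mathbb R^3$, $0\notin E$, and $|h|+|x||\partial h|$ is as small as we wish. In particular $|x|^2$ is strictly $g$-convex.

We say that surfaces $\Sigma_n$ converge to a *staircase* with axis a line $\mathcal A$ if:

* their curvature blows up at every point of $\mathcal A$;
* on compact sets disjoint from $\mathcal A$, they consist of two interlaced multivalued graphs whose sheets converge smoothly to the foliation by planes orthogonal to $\mathcal A$.

Thus one turn around $\mathcal A$ takes each sheet to the second next sheet.

**Theorem A** (Colding–Minicozzi, Meeks–Rosenberg, Meeks). *Let $g_n\to g_0$ smoothly on compact subsets of $\mathbb R^3$, and let $\Sigma_n$ be $g_n$-minimal surfaces. Suppose that for each $R$ and all large $n$, $\Sigma_n\cap B_R$ is properly embedded in $B_R$ and its components are disks. If $|A|$ does not tend to zero locally uniformly, then a subsequence converges either to a staircase, or smoothly with multiplicity one to a helicoid.*

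The staircase alternative is [CM1, Theorem 0.1 and Corollary 0.4] together with [Me]. If the curvature stays locally bounded, a nonflat leaf of the limit has multiplicity one and is simply connected. It is a helicoid by [MR, CM2], and it is the only leaf by [HM].

This theory is written in $\mathbb R^3$ but applies to blow-ups of any Riemannian three-manifold; see [MPR3] and the final remark of [W]. A sequence $g_n$ as above is such a blow-up. To see this, pass to a rapidly convergent subsequence and implant disjoint shrunken copies of $(B_{R_n},g_n)$, with $R_n\to\infty$ slowly, in a flat torus.

The next results are used only for the flat metric. We call a surface *stable* if its two-sided cover is stable.

**Theorem B** (Meeks–Pérez–Ros).

1. *A limit leaf of a minimal lamination is stable* [MPR1].
2. *Let $L\subset\mathbb R^3\setminus\{0\}$ be a connected stable minimal surface in which every divergent path of finite length tends to $0$. Then $\overline L$ is a plane* [MPR2, Stability Lemma].
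3. *Let $\mathcal W\subset\mathbb R^3$ be closed and countable, and let $L$ be a nonflat leaf of finite genus of a minimal lamination of $\mathbb R^3\setminus\mathcal W$. Then $\overline L$ is a smooth properly embedded minimal surface* [MPR4, Theorem 1.4, items 6 and 7, for the constant sequence $L$].

We also use the strong half-space theorem [HM]: two disjoint properly immersed minimal surfaces in $\mathbb R^3$ are parallel planes.

### The case of quadratic area growth

Suppose $\operatorname{Area}(E\cap B_R)=O(R^2)$. The ambient curvature is $O(|x|^{-2-\tau})$, so it is integrable over $E$. By the Gauss equation, so is $K_g^+$.

Cap off $E$ with a disk. For a complete plane with integrable $K^+$, intrinsic balls satisfy $2\operatorname{Area}(\mathcal B_R)/R^2\to2\pi-\int K$, whether or not the integral is finite [SST, Chapter 5]. Hence $K_g$ is integrable, and then so is $|A_g|^2$. Quadratic area growth also implies parabolicity, so $E$ is conformally a punctured disk. This is case (I).

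**From now on, $E$ does not have quadratic area growth.** We prove (II). Note that (b) implies infinite total curvature.

**Lemma 3.** *There is no sequence of essential simple closed curves $\gamma_n\subset E\cap\{\lambda_n/C\le|x|\le C\lambda_n\}$ of length at most $C\lambda_n$, with $\lambda_n\to\infty$. Consequently $\lambda^{-2}\operatorname{Area}(E\cap\{\lambda<|x|<2\lambda\})\to\infty$.*

*Proof.* For large $C_0$, the field $Y=(1+C_0|x|^{-\tau})x$ satisfies $\operatorname{div}_EY\ge2$. So the annulus between $\partial E$ and $\gamma_n$ has area $O(\lambda_n^2)$. Let $V(R)$ be its area in $B_R$. For almost every large $R<\lambda_n/C$, the divergence theorem gives
$$2V(R)\le(1+CR^{-\tau})RV'(R)+C.$$
Integrating yields $V(R)\le CR^2$ uniformly in $n$. The annuli exhaust $E$, so $E$ has quadratic area growth, a contradiction.

The last claim follows from the coarea formula, since every large transverse sphere contains an essential curve of $E$. ∎

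**Lemma 4.** *If $|q|$ is large and $r\le|q|/10$, every component of $E\cap B_r(q)$ is a disk.*

*Proof.* Scale and rotate so that $q=e_3$ and $\partial E\subset B_{1/10}$. A simple closed curve in $E\cap B_r(q)$ bounds, alone or together with $\partial E$, a compact connected region $U\subset E$. By convexity, $U\subset B_2$.

The classical cone barrier $Q=|x'|^2-\frac12(x_3-\frac12)^2$ is negative on $\overline B_{1/10}(0)\cup\overline B_{1/10}(e_3)$. It is strictly subharmonic on $U\setminus B_{1/10}$. Hence $Q<0$ on $U$, and $U$ misses $\{x_3=\frac12\}$. Thus $U$ is a disk in $\{x_3>\frac12\}$. Finally, $|x-q|^2$ is subharmonic on $U$, so $U\subset B_r(q)$. ∎

## 3. The shape of $E$ at all scales

Define the curvature scale
$$\varrho(x)=\inf_{q\in E}\big(|x-q|+|A|(q)^{-1}\big).$$
It is positive and 1-Lipschitz, it satisfies $\varrho\le|x|+C$, and $\varrho|A|\le1$ on $E$.

For $x\in E$, let $\sigma(x)$ be the least $d\le\varrho(x)$ such that $E$ meets both segments $x\pm(0,d]N(x)$. If there is no such $d$, put $\sigma(x)=\varrho(x)$. Set
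$$\kappa=\sigma/\varrho\in(0,1],\qquad \alpha=\sqrt\tau\in(\tau,1).$$

**Lemma 5.** *Let $x_n\in E$ diverge, and suppose $(E-x_n)/\varrho(x_n)$ converges to a helicoid or a staircase. The limit is a staircase if and only if $\kappa(x_n)\to0$. In that case the sheet through $x_n$ converges to the universal cover of $\mathbb C^*$, with $x_n$ corresponding to $z=1$. Locally uniformly on this cover,*
$$\varrho/\varrho(x_n)\to|z|,\qquad\sigma/\sigma(x_n)\to1.$$

*Proof.* Only the last limit is not immediate from the definitions. The gap to either adjacent sheet is a positive solution of a linear elliptic equation whose coefficients converge to those of the Laplacian. By Harnack's inequality, the normalized gap subconverges to a positive harmonic function on the universal cover of $\mathbb C^*$. Such a function is constant. ∎

By Lemma 4 and Theorem A, the hypothesis of Lemma 5 holds along a subsequence whenever $\varrho(x_n)/|x_n|\to0$. Hence there is $\delta>0$ with the following property. If
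$$|x|>1/\delta,\qquad\varrho(x)<\delta|x|,\qquad\kappa(x)<\delta,\tag{1}$$
then $E$ is close to a staircase near $x$ at scale $\varrho(x)$. Moving radially along the sheet gives points $x^\pm$ with
$$\varrho(x^\pm)=2^{\pm1}\varrho(x),\qquad\kappa(x^+)\le2^{-\alpha}\kappa(x),\qquad\kappa(x^-)\ge2^{\alpha}\kappa(x).\tag{2}$$
The paths from $x$ to $x^\pm$ have length at most $2\varrho(x)$, and $\varrho,\sigma$ vary along them by bounded factors. We call iterating $x\mapsto x^+$ *ascending*, and iterating $x\mapsto x^-$ *descending*.

**Proposition 6.** *For any $\lambda_n\to\infty$, a subsequence of $E_n=E/\lambda_n$ converges to a staircase whose axis passes through $0$.*

*Proof.* Pass to a subsequence along which the curvature scales $\varrho_n$ of $E_n$ converge to a function $\varrho_\infty$. Put $S=\{\varrho_\infty=0\}\setminus\{0\}$. Off $S\cup\{0\}$, a further subsequence converges to a Euclidean minimal lamination $\mathcal L$.

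Limit leaves are stable by Theorem B(1). A non-limit leaf of multiplicity greater than one is also stable, because the difference of the outermost sheets produces a positive Jacobi field.

*Step 1. The closure of each stable leaf is a plane meeting $S$ in a countable set. Every point of $S$ lies on such a plane.*

By Lemma 5 we can fix $\delta'\ll\delta$ with the following property. Near a distant point where $\kappa\ge\delta$ and $\varrho<\delta'|x|$, the surface $E$ is very close, at scale $\varrho$, to a large strictly unstable piece of a helicoid. This part of $E$ also contains points with $\kappa<\delta$.

Consider chains of points in $E_n$, consecutive points being related as in (2). Suppose their lower ends tend to some $q\in S$, with $\varrho_n\to0$, and their upper ends have $\varrho_n$ comparable to $\delta|q|$. By (2), $\kappa\to0$ at any fixed number of steps from the upper end. So the sheets along the chains close up in the limit. They become nearly flat and round annuli, of radii comparable to $2^{-j}\delta|q|$, each overlapping the next.

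The union of these annuli is an embedded annulus of infinite modulus that converges to $q$. Its conformal harmonic parametrization extends across the puncture, and embeddedness rules out a branch point. We obtain a smooth disk $U_q$ about $q$, of radius comparable to $\delta|q|$, such that $U_q\setminus\{q\}$ lies in one leaf. This leaf is stable, since several sheets converge to it.

Every $q\in S$ has such a disk. Take points of $E_n$ tending to $q$ with $\varrho_n\to0$, move them slightly if necessary so that $\kappa<\delta$, and ascend.

Now let $L$ be a stable leaf, and let $\widehat L$ be $L$ with all such punctures filled in. It is stable because points have zero capacity. Suppose $x\in L$ satisfies $\varrho_\infty(x)<\delta'|x|/2$. Descend from points $x_n\in E_n$, $x_n\to x$, until $\kappa\ge\delta$. The number of steps tends to infinity, since otherwise $L$ would contain an unstable, nearly helicoidal piece. Ascending from $x_n$ as well, we find that $x$ lies in some $U_q$, within distance $C\delta'|x|$ of its center.

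It follows that every $x\in L$ is the center of a compact intrinsic ball in $\widehat L$ of radius $c|x|$. By Theorem B(2), $\overline L$ is a plane. Its points in $S$ are the filled punctures, which are countable.

*Step 2. Every leaf is flat.*

A nonflat leaf $L$ is unstable by Step 1, so it is a non-limit leaf of multiplicity one. Its compact subdomains therefore lift to $E_n$, and $L$ has genus zero.

The planes of Step 1 are parallel, and $L$ crosses none of them. So $\overline L$ meets at most two of them, and $(\overline L\cap S)\cup\{0\}$ is closed and countable. By Theorem B(3), $\overline L$ is a properly embedded minimal surface.

The same holds for any other nonflat leaf. The strong half-space theorem then shows that $L$ is the only leaf, so $S=\emptyset$. Thus $E_n\cap\{1<|x|<2\}$ has bounded area, contradicting Lemma 3.

After a rotation, all leaves are horizontal, and $|A|\to0$ locally uniformly off $S\cup\{0\}$.

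*Step 3. The singular set.*

We argue as in [W]. Let $q_j\in S$ and $r_j/|q_j|\to0$. Apply Theorem A to $(E_{n(j)}-q_j)/r_j$, with $n(j)$ sufficiently large. It shows that $(S-q_j)/r_j$ converges to the vertical axis.

Take first $r_j\to0$. Near each of its points, $S$ is then a graph with zero derivative over a closed subset of the $x_3$-axis. This subset has no gaps, since an endpoint of a gap would have a one-sided blow-up. Hence $S$ is a union of vertical lines and of vertical half-lines ending at $0$.

Taking $r_j=1$ and $|q_j|\to\infty$ shows that at most one of these goes up and at most one goes down. So either $S$ lies in the $x_3$-axis, or it is a single line disjoint from that axis.

*Step 4. Conclusion.*

Suppose $S$ misses the $x_3$-axis. Choose a cylinder $Z=\{|x'|\le b,\ |x_3|\le1\}$ disjoint from $S$. For large $n$, a component of $E_n\cap Z$ that reaches height $\pm\frac12$ is a graphical disk. So the component containing $\partial E_n$ stays in $\{|x_3|<\frac12\}$. Its other boundary curves are embedded, closed and nearly horizontal, hence graphs over the circle $|x'|=b$. One of them is essential, contradicting Lemma 3.

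Thus $S$ is nonempty and lies in the axis. By Theorem A, $E_n$ is a double spiral on a small cylinder around a point of $S$. This structure propagates vertically, because a properly embedded, nearly horizontal spiral can neither stop nor accumulate. It propagates radially, because the sheets are nearly horizontal graphs. Finally, the curvature blows up along the whole axis, since near a regular point the sheets would be single-valued. ∎

Lemma 5 now applies, after passing to a subsequence, to every divergent sequence in $E$. After decreasing $\delta$, we may therefore drop the condition $\varrho<\delta|x|$ from (1).

**Lemma 7.** *After a rotation, everywhere on $E$,*
$$|N\times e_3|+\varrho|A|\le C\big(\kappa^\alpha+|x|^{-\tau}\big).\tag{3}$$
*In particular, all the limiting helicoids and staircases are vertical.*

*Proof.* We first show that
$$\varrho|A|\le CW,\qquad W:=\kappa^\alpha+(\varrho/|x|)^\alpha|x|^{-\tau}.\tag{4}$$
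Suppose not. The functions $\varrho|A|/(W+1/j)$ are bounded, but their suprema tend to infinity. Choose $x_j$ where at least half of the supremum is attained, and put $\omega_j=(\varrho|A|)(x_j)\le1$. Then $W(x_j)=o(\omega_j)$. So $x_j$ diverges, $\kappa(x_j)\to0$, and we are in the staircase case of Lemma 5.

After rescaling, the original origin either escapes to infinity or tends to a point of the axis. So on the limiting sheet, $\lim|x|/|x_j|$ lies between $1$ and $|z|$. With Lemma 5 this gives
$$\limsup_j\frac{\varrho|A|}{\omega_j}\le2\limsup_j\frac{W+1/j}{W(x_j)+1/j}\le2\max(|z|,|z|^{-1})^\alpha.$$

Write the rescaled sheet as the multivalued graph of a function $f_j$ over its tangent plane at $x_j$. It solves an equation $\sum a_j^{kl}\partial_{kl}f_j=b_j$. Here $a_j^{kl}$ tends smoothly to the identity, and, locally in $C^1$,
$$b_j=O\big(\varrho(x_j)|x_j|^{-1-\tau}\big)=o(\omega_j).$$
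By Schauder estimates, $f_j/\omega_j$ subconverges in $C^2_{\rm loc}$ to a harmonic function $f$ with $f_{zz}(1)\ne0$.

The change of $f_j$ over one turn is $O(\kappa(x_j))=o(\omega_j)$, so $f$ is single-valued on $\mathbb C^*$. The holomorphic function $zf_{zz}$ is $O(\max(|z|,|z|^{-1})^\alpha)$ with $\alpha<1$, so it is constant. This constant is the residue of $(f_z)_z$, which is zero. The contradiction proves (4).

Now ascend indefinitely from a distant point $x$ with $\kappa(x)<\delta$. The $j$-th point $x_j$ satisfies
$$\varrho(x_j)=2^j\varrho(x),\qquad\kappa(x_j)\le2^{-\alpha j}\kappa(x),\qquad|x_j|\ge c\big(|x|+\varrho(x_j)\big).$$
By (4), the total variation of $N$ along the path is at most
$$C\sum_jW(x_j)\le C\big(\kappa(x)^\alpha+|x|^{-\tau}\big).$$
So $N$ has a limit along the path. The path passes through all large values of $\varrho$, so this limit is parallel to the axis of every blow-down in Proposition 6. That axis is therefore unique, and we make it vertical.

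This proves (3) at distant points where $\kappa<\delta$. Elsewhere (3) is trivial. ∎

## 4. A global parametrization

Write $\langle t\rangle=(1+t^2)^{1/2}$. The symbol $\asymp$ means comparable up to constants.

### The axis

Let $\Gamma=\{N_3=0\}\subset E$. By (3), $\kappa$ is bounded below at distant points of $\Gamma$. Rescalings at these points therefore converge to vertical helicoids with axis through the origin. So outside a compact set, $\Gamma$ is a smooth curve whose tangent tends to the vertical, and $N$ rotates along it with nonzero speed.

The set $\Gamma$ contains points of arbitrarily large positive and negative height. Indeed, Proposition 6 gives points of $E$ within $o(\lambda)$ of $\pm\lambda e_3$ with $\varrho=o(\lambda)$. Descending from them leads to a nearly helicoidal region.

Thus $\Gamma$ contains an upper and a lower arc, each a graph over a vertical half-line. Parametrize them as $p(\theta)=(a(\theta),t(\theta))$ with $N(p(\theta))=(ie^{i\theta},0)$, and put $s=|t'|$. Smooth convergence and Proposition 6 give
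$$s\asymp\varrho(p),\qquad|a'|+|s'|=o(s),\qquad s+|a|=o(|t|).\tag{5}$$
In particular $\theta$ has infinite range on each arc. After a reflection, $t'>0$ on the upper arc.

### The rays

We lift the lines $r\mapsto a(\theta)+re^{i\theta}$ to curves
$$X(\theta,r)=\big(a(\theta)+re^{i\theta},\,u(\theta,r)\big)\in E,\qquad u(\theta,0)=t(\theta).$$
Fix a large constant $K$ and let $|\theta|$ be large.

Near $p(\theta)$, write $E$ as a graph $f(\theta,r,z)$ over its vertical tangent plane, for $|r|\le Ks$ and $|z|\le s$. The function $f$ vanishes to second order at $r=z=0$. For the model helicoid it equals $\pm r\tan(z/s)$. Hence $r^{-2}f(\theta,r,r\zeta)$ is smooth, and by the implicit function theorem it has a unique small zero $\zeta(\theta,r)$. Put $u=t+r\zeta$. After rescaling, $X$ converges smoothly to the usual parametrization of the helicoid.

If $|\theta_n|\to\infty$ and $r_n/s(\theta_n)\to\infty$, then $(E-p(\theta_n))/r_n$ subconverges to the vertical staircase with axis through $0$. This follows from Theorem A or Proposition 6, together with Lemma 7. So for large $K$ and all $r\ge Ks$, the part of $E$ in
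$$\{r/2\le|x'-a|\le4r,\ |x_3-t|\le r\}$$
consists of sheets of slope at most $1/10$. On them $\varrho\asymp r$. By Lemma 5, $\sigma$ changes by a factor of at most $2^{1-\alpha}$ along a radial segment from radius $r$ to radius $2r$.

The lift therefore extends to all $r\in\mathbb R$, with $|u-t|\le|r|/10$. Put
$$\ell=|r|+s,\qquad D=|r|+\langle t\rangle.$$
Then at $X(\theta,r)$,
$$\varrho\asymp\ell,\qquad|X|\asymp D,\qquad C^{-1}(s/\ell)^{1-\alpha}\le\sigma/s\le C(\ell/s)^{1-\alpha}.\tag{6}$$

### Joining the upper and lower parts

For $|r|\ge Ks$, the points $X(\theta,r)$, $X(\theta+\pi,-r)$ and $X(\theta+2\pi,r)$ have horizontal projections within $o(s)$ of one another. They lie on three consecutive sheets, in the order given by the sign of $t'$. This is clear at $|r|=Ks$, and it persists as $|r|$ grows.

On a very large vertical cylinder, $E$ is a double spiral. The two ends of a curve $X(\theta,\cdot)$ lie on different spirals, because $N_3$ has opposite signs on them. The upper arc makes the spirals right-handed, so $t'>0$ on the lower arc too. The sign of $N_3$ then shows that the upper and lower rays with $r>0$ lie on the same spiral.

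Add a multiple of $2\pi$ to $\theta$ on the lower arc, so that the two angle parameters agree under continuation along this spiral. By the statement about consecutive sheets, they then agree along the other spiral as well.

Shorten the arcs so that they correspond to $|\theta|\ge\theta_0$. Extend $p$ smoothly to $\mathbb R$, with $s=t'>0$ and $t(0)=0$. Continuing the outer sheets defines $X$ on
$$\Omega=\mathbb R^2\setminus\big((-\theta_0,\theta_0)\times(-r_0,r_0)\big)$$
for some large $r_0$. The bounds (6) hold on $\Omega$ by the same argument.

### Estimates and conformal type

Set
$$\eta=(s/\ell)^\tau+D^{-\tau}.$$
By (6), $\kappa^\alpha\le C(s/\ell)^\tau$. We use (3) where $|r|\ge Ks$. Where $|r|\le Ks$ we have $\eta\asymp1$, and we use the helicoid model. This gives
$$|N\times e_3|+\ell|A|+|u_r|+\frac{|u_\theta|}{\ell}+\frac{|u-t|}{\ell}\le C\eta.\tag{7}$$
The last term is bounded by integrating $u_r$. It follows that, in the frame $(\partial_r,\ell^{-1}\partial_\theta)$,
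$$X^*g=\mathrm{Id}+O(\eta),\quad\text{and }X^*g\text{ is uniformly positive definite.}\tag{8}$$
The ordering of the sheets and the slope bound give
$$u(\theta+2\pi,r)-u(\theta,r)\ge-Cs\eta.\tag{9}$$

The map $X$ is a proper local diffeomorphism, so it is a finite covering over a subend of $E$. Its degree is one, because $X^{-1}(\Gamma)=\{r=0\}$ and $X$ is injective there. This proves (a) and (b) of Theorem 1.

In coordinates $(\theta,\xi)$ with $r=s(\theta)\sinh\xi$, (5) and (8) give $X^*g\asymp\ell^2(d\theta^2+d\xi^2)$. So a subend of $E$ is quasiconformal to a neighborhood of infinity in $\mathbb C$. Hence $E$ is conformally a punctured disk.

**Lemma 8.** *The function $t(\theta)$ has at most polynomial growth.*

*Proof.* On $\{r\ge C\langle t(\theta)\rangle\}$, with $C$ large, use coordinates $x'=e^{\xi+i\vartheta}$. By (5), $(\vartheta,\xi)$ is $C^1$-close to $(\theta,\log r)$. So this part of $E$ contains the graph of a function $f(\vartheta,\xi)$ over $\{\xi>\xi_0(\vartheta)\}$, where $\xi_0=\log\langle t(\vartheta)\rangle+C$. The function $\xi_0$ is Lipschitz by (5).

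Put $d=\xi-\xi_0(\vartheta)$, so that $\eta\le Ce^{-\tau d}$. After increasing the constant in $\xi_0$, the function
$$\omega=f(\vartheta+2\pi,\xi)-f(\vartheta,\xi)$$
is defined and positive for $d>0$. It is comparable to $\sigma$.

Subtract the minimal surface equations of the two sheets and use (7). This shows that $\omega$ solves a uniformly elliptic linear equation in $(\vartheta,\xi)$ whose lower-order coefficients are $O(e^{-\tau d})$. Harnack's inequality therefore holds with a uniform constant on the disk of radius $cd$ about each point.

A chain of $O(\log(2+|\vartheta|))$ such disks joins $(\vartheta,\xi_0(\vartheta)+1)$ to a fixed point. So $\omega\le C\langle\vartheta\rangle^C$ on $\{d=1\}$. There $\ell\asymp\langle t\rangle$, and (6) gives $\sigma\ge cs^2/\langle t\rangle$. Thus $t'\le C\langle t\rangle^{1/2}\langle\theta\rangle^C$, and integration finishes the proof. ∎

## 5. The mass formula

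### The source term

Define
$$H=\sum_{j=1}^2\Big(\tfrac12\partial_3h_{jj}-\partial_jh_{j3}\Big),\qquad F(t)=\int_{\mathbb C}\partial_3H(x',t)\,dx'.$$
Since $E$ is minimal, $\Delta_Ex_3$ is the trace over $TE$ of the $g$-Hessian of $x_3$. Expanding the Christoffel symbols and using (7), we get
$$\Delta_Ex_3=H(X)+O(\eta D^{-1-\tau})=H\big(p(\theta)+re^{i\theta}\big)+O(\eta D^{-1-\tau}).\tag{10}$$

The linearized scalar curvature $R_1=\sum_{i,j}(\partial_i\partial_jh_{ij}-\partial_j^2h_{ii})$ differs from the scalar curvature by $O(|x|^{-2-2\tau})$. So it is integrable, and $\int_{\mathbb R^3}R_1=16\pi m$ by the divergence theorem. Direct expansion gives
$$R_1=-2\partial_3H+\sum_{j=1}^2\partial_j\Big(\sum_{k=1}^2\partial_kh_{jk}-\partial_j\operatorname{tr}h\Big).$$
The last sum integrates to zero on each horizontal plane. Hence
$$F\in L^1(\mathbb R),\qquad\int_{\mathbb R}F=-8\pi m.\tag{11}$$

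### The equation on the parameter plane

Put $r=\sinh y$ and $w=(\theta,y)$. Below, $\nabla$ and $\Delta$ are the flat operators in $w$. Extend $u$ smoothly to the whole plane, with $u(\theta,0)=t(\theta)$. Then (9) holds everywhere, with a larger constant. Set
$$\beta=2\tau-1\in(0,\tau),\qquad T(\Lambda)=t(\Lambda)-t(-\Lambda)=\int_{-\Lambda}^{\Lambda}s\,d\theta.$$

**Lemma 9.** *Let $\phi$ be Lipschitz and supported in $\{|w|\le2\Lambda\}$, with $|\phi|+\Lambda|\nabla\phi|\le C$. Then, as $\Lambda\to\infty$,*
$$\int\nabla u\cdot\nabla\phi\,dw+\iint H\big(p(\theta)+re^{i\theta}\big)\,\phi\,|r|\,dr\,d\theta=o(\Lambda)+O\big(\Lambda^{-\beta}T(2\Lambda)\big).$$

*Proof.* Write $T=T(2\Lambda)$. By considering $T\ge\Lambda$ and $T\le\Lambda$ separately, we see that
$$T^{1-\beta}\le\Lambda^{1-\beta}+\Lambda^{-\beta}T.\tag{12}$$
Green's formula for $X^*g$ on $\Omega$ reads
$$\int g(\nabla^Eu,\nabla^E\phi)\,dA+\int\phi\,\Delta_Eu\,dA=O(1).$$
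We compare each term with its counterpart in the lemma. The omitted rectangle contributes $O(1)$.

*The source term.* By (8), $dA=(|r|+O(\ell\eta))\,dr\,d\theta$. Also $\ell\eta\le C(1+s^\tau)D^{1-\tau}$. By (10), the error is at most
$$C\iint\ell\eta D^{-1-\tau}\,dr\,d\theta\le C\int_{-2\Lambda}^{2\Lambda}(1+s)\langle t\rangle^{-\beta}d\theta\le o(\Lambda)+CT^{1-\beta}.$$
Here we used $2\tau>1$, $|t|\to\infty$ and $s\,d\theta=dt$.

*The gradient term.* Put $\ell_0=\langle r\rangle$. With respect to $dr\,d\theta$, the flat integrand is
$$\ell_0u_r\phi_r+\ell_0^{-1}u_\theta\phi_\theta,$$
and $\ell_0|\phi_r|+|\phi_\theta|\le C/\Lambda$.

Where $|r|\ge\langle t\rangle$, we have $\ell\asymp\ell_0$ and $\ell/\ell_0=1+O(\eta)$. By (7) and (8), the two integrands differ there by at most $C\eta^2/\Lambda$. Where $|r|\le\langle t\rangle$, each of them is at most $C(\eta+s/\ell_0)/\Lambda$ in absolute value.

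Since $s\le C\langle t\rangle$, integration in $r$ bounds the difference by
$$\frac C\Lambda\Big((1+s^\tau)\langle t\rangle^{1-\tau}+s\log(2\langle t\rangle)\Big).$$
Hölder's inequality gives $\int s^\tau d\theta\le CT^\tau\Lambda^{1-\tau}$, and Lemma 8 gives $\log T\le C\log\Lambda$. So the total error is at most
$$C\big(T^{1-\tau}+T\Lambda^{-\tau}+T\Lambda^{-1}\log\Lambda\big).$$
Now apply (12). ∎

Define the separation function and its rescalings by
$$v(\theta,y)=\frac{u(\theta+2\pi,y)-u(\theta,y)}{2\pi},\qquad v_\Lambda(w)=v(\Lambda w).$$
Put $P(\Lambda)=T(\Lambda)/\Lambda$. Let $\mathcal E$ denote any quantity of the form
$$o(1)+O\big(\Lambda^{-\beta}P(2\Lambda)\big).$$

**Proposition 10.** *Let $\psi$ be supported in the closed unit disk, with $\psi$ and $\partial_\theta\psi$ Lipschitz. Then*
$$\int\nabla v_\Lambda\cdot\nabla\psi\,dw=8m\,\psi(0)+\mathcal E.\tag{13}$$
*Moreover, the negative part of $v_\Lambda$ satisfies*
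$$\int_{|w|\le1}v_\Lambda^-\,dw=\mathcal E.\tag{14}$$

*Proof.* Let $\Psi(w)=\psi(w/\Lambda)$. Apply Lemma 9 to
$$\phi(\theta,y)=\frac\Lambda{2\pi}\big(\Psi(\theta-2\pi,y)-\Psi(\theta,y)\big).$$
After a shift in $\theta$, the gradient term equals $\Lambda\int\nabla v_\Lambda\cdot\nabla\psi$. The source term equals
$$\frac\Lambda{2\pi}\iint\Big[H\big(p(\theta+2\pi)+re^{i\theta}\big)-H\big(p(\theta)+re^{i\theta}\big)\Big]\Psi\,|r|\,dr\,d\theta.$$
By the fundamental theorem of calculus and Fubini's theorem, this is
$$\frac\Lambda{2\pi}\int_{\mathbb R}d\xi\int_{\xi-2\pi}^{\xi}d\theta\int_{\mathbb R}dH_{p(\xi)+re^{i\theta}}\big(p'(\xi)\big)\,\Psi(\theta,y)\,|r|\,dr.$$

Replace $\Psi(\theta,y)$ by $\Psi(\xi,0)$. The two differ by at most $C\Lambda^{-1}\log(2+|r|)$. Since $|dH|\le CD^{-2-\tau}$ and $|p'|\le Cs$, the resulting error is at most
$$C\int_{-2\Lambda}^{2\Lambda}s\,\langle t\rangle^{-\tau}\log(2\langle t\rangle)\,d\xi\le CT(2\Lambda)^{1-\beta}.$$
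By (12), this is of the form $\Lambda\mathcal E$.

For fixed $\xi$, the points $re^{i\theta}$ now cover $\mathbb C$ exactly twice. The horizontal derivatives of $H$ integrate to zero over each horizontal plane. What remains is
$$\frac\Lambda\pi\int F(t(\xi))\,\psi(\xi/\Lambda,0)\,t'(\xi)\,d\xi=\Lambda\big(-8m\,\psi(0)+o(1)\big),$$
by (11) and dominated convergence. This proves (13).

For (14), note that $\eta\le C\min\{1,(\langle t\rangle/|r|)^\tau\}$, so $\int_{\mathbb R}\eta\,dy\le C\log(2\langle t\rangle)$. By (9) and Lemma 8,
$$\int_{|w|\le1}v_\Lambda^-\le C\Lambda^{-2}\int_{-\Lambda}^\Lambda s\log(2\langle t\rangle)\,d\theta\le C\,\frac{\log\Lambda}{\Lambda}\,P(\Lambda).\qquad∎$$

### Proof of Theorem 1(c)

**The sign of the mass.** Let $\chi$ be a smooth radial function with $\int\chi=1$, positive in the open unit disk and zero outside it. Put
$$I(\Lambda)=\int v_\Lambda\,\chi\,dw.$$
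The function $\psi(w)=\int_{|w|}^\infty\xi\,\chi(\xi)\,d\xi$ satisfies $\nabla\psi=-w\chi$ and $\psi(0)=1/(2\pi)$. So (13) gives
$$\Lambda I'(\Lambda)=-\frac{4m}\pi+\mathcal E.\tag{15}$$

Next take $\psi=|y|\zeta$, where $\zeta$ is smooth, even in $y$ and supported in the unit disk. Then $\Delta\psi=2\zeta\,\delta_{\{y=0\}}+b$, with $b$ continuous and supported in $\operatorname{supp}\zeta$. So (13) gives
$$2\int v_\Lambda(\theta,0)\,\zeta(\theta,0)\,d\theta=-\int v_\Lambda b\,dw+\mathcal E.\tag{16}$$
Recall that $2\pi v(\theta,0)=t(\theta+2\pi)-t(\theta)>0$. Choose $\zeta\ge0$, equal to $1$ on $\{|w|\le1/3\}$ and supported in $\{|w|\le1/2\}$. Then $|b|\le C\chi$, and (14) and (16) yield
$$P(\Lambda/4)\le C\,I(\Lambda)+\mathcal E.\tag{17}$$

By Lemma 8, $P=O(\Lambda^k)$ for some $k$. Integrating (15) and using (17) improves this to $P=O(\Lambda^{k'})$ for every $k'>\max(k-\beta,0)$. After finitely many such steps the exponent is less than $\beta$, and then $\mathcal E=o(1)$. Now (15) gives
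$$\frac{I(\Lambda)}{\log\Lambda}\to\mu:=-\frac{4m}\pi.$$
By (14), $I(\Lambda)\ge-o(1)$. Hence $\mu\ge0$, that is, $m\le0$.

**The height of the axis.** Replacing $\Lambda$ by a fixed multiple shows that (13), (14) and (16) hold on every fixed disk, with errors $o(1)$. It also shows that $v_\Lambda/\log\Lambda$ is bounded in $L^1_{\rm loc}(\mathbb R^2)$.

By (13) and (14), every weak limit of $v_\Lambda/\log\Lambda$ is a nonnegative harmonic function on $\mathbb R^2$. It is therefore constant, and testing against $\chi$ shows that the constant is $\mu$.

Since $\Delta(|y|\zeta)$ has total mass zero, $\int b=-2\int\zeta(\theta,0)\,d\theta$. So (16) shows that the positive measures $v_\Lambda(\theta,0)\,d\theta/\log\Lambda$ converge weakly to $\mu\,d\theta$. Evaluating on $[0,1]$ and $[-1,0]$, and using the monotonicity of $t$, we obtain
$$\frac{t(\theta)}{\theta\log|\theta|}\to\mu\qquad(|\theta|\to\infty).$$

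**The area.** Let $\nu(R)$ be the length of the interval $\{\theta:|t(\theta)|\le R\}$. By (5), (7) and (8), uniformly on $\{D\le CR\}$,
$$X=(re^{i\theta},t)+o(R),\qquad dA=(|r|+o(R))\,dr\,d\theta.$$

If $\mu>0$, then $\nu(R)\sim2R/(\mu\log R)$. Therefore
$$\operatorname{Area}(E\cap B_R)\sim\int(R^2-t(\theta)^2)_+\,d\theta=\int_0^R2\xi\,\nu(\xi)\,d\xi\sim\frac{4R^3}{3\mu\log R}.$$

If $\mu=0$, then $R^{-1}\nu(R)\log R\to\infty$, while $\operatorname{Area}(E\cap B_R)\ge cR^2\nu(R/2)$.

In both cases,
$$\frac{R^3}{\operatorname{Area}(E\cap B_R)\log R}\to\frac{3\mu}4=-\frac{3m}\pi.$$
This completes the proof of Theorem 1. ∎
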